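\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{construction}[theorem]{Construction}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{remarks}[theorem]{Remarks}
\newtheorem{notation}[theorem]{Notation}
\DeclareMathOperator{\Diff}{Diff}
\DeclareMathOperator{\id}{id}
\DeclareMathOperator{\inte}{int}
\DeclareMathOperator{\SWF}{SWF}
\DeclareMathOperator{\BF}{BF}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Th}{Th}
\newcommand{\Pin}{\mathrm{Pin}(2)}
\newcommand{\BC}{\mathbb C}
\newcommand{\BH}{\mathbb H}
\newcommand{\BR}{\mathbb R}
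\newcommand{\BT}{\mathbb T}
\newcommand{\BZ}{\mathbb Z}
\newcommand{\tR}{\widetilde{\mathbb R}}
\newcommand{\mG}{\mathcal G}
\newcommand{\fs}{\mathfrak s}
\newcommand{\Rs}{R^{\mathrm{std}}}
\newcommand{\Gs}{G^{\mathrm{std}}}
\newcommand{\stwostwo}{S^2\times S^2}

\begin{document}

\title[Exotic 3-balls and 3-spheres]{Exotic 3-balls in $S^2\times S^2$ and 3-spheres in the stabilized $S^1\times S^3$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The smooth 4-dimensional Schoenflies conjecture would follow if topologically isotopic non-separating 3-spheres in $S^1\times S^3$ were always smoothly isotopic. We show that the latter statement is false after one stabilization by $S^2\times S^2$. Along the way we find 3-balls in $S^2\times S^2$, bounded by the unknot, that are topologically but not smoothly isotopic. The Schoenflies conjecture itself remains open.
\end{abstract}

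\maketitle
\setcounter{section}{-1}

\section{Introduction}

Let $V=S^1\times S^3$ and $S=x_0\times S^3$, and let $V_k=V\#_k\stwostwo$, with the sums taken away from $S$. Call a smooth 3-sphere in $V_k$ \emph{exotic} if it is topologically but not smoothly isotopic to $S$. A counterexample to the smooth 4-dimensional Schoenflies conjecture (SS4) would give an exotic sphere in $V$. Indeed, such a sphere can be placed in $(0,1)\times S^3\subset V$ so as to separate the two ends. There it is topologically parallel to $S$, whereas a smooth isotopy to $S$ would lift to $\BR\times S^3\subset S^4$.

Budney and Gabai \cite{BG1} and Watanabe \cite{Wa} found non-separating spheres in $V$ that are not isotopic to $S$, and with them knotted 3-balls in $S^4$. The Budney--Gabai examples turned out to be topologically knotted \cite{BG2}. Gabai \cite{Ga2} proved that every diffeomorphism of $V$ homotopic to $\id$ becomes isotopic to $\id$ in some $V_k$, and used this to recast SS4 as a problem about Whitney discs in the manifolds $V_k$. We show that exotic spheres appear in the first of these manifolds.

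\begin{theorem}\label{main}
There is a diffeomorphism $\phi$ of $V_1=S^1\times S^3\#\stwostwo$, supported in a compact contractible submanifold, such that $\phi(S)$ is exotic. The topological isotopy class of $S$ contains at least four smooth isotopy classes.
\end{theorem}

\begin{theorem}\label{balls}
The unknotted 2-sphere in $\stwostwo$ bounds four smooth 3-balls which are topologically isotopic rel boundary, and no two of which are smoothly isotopic rel boundary.
\end{theorem}

Let $\Rs$ and $\Gs$ be the two factor spheres in the summand of $V_1$. The \emph{stabilization number} of a diffeomorphism of $V$ is the least $k$ for which it becomes isotopic to $\id$ in $V_k$. By \cite{Ga2} this is also the least number of nested eyes in a pseudo-isotopy to $\id$.

\begin{corollary}\label{alternative}
At least one of the following holds.

i) The sphere $\phi(\Rs)$, which is topologically isotopic to $\Rs$, cannot be smoothly isotoped to meet $\Gs$ transversely in one point.

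ii) Some diffeomorphism of $S^1\times S^3$ homotopic to $\id$ has stabilization number at least two.
\end{corollary}

\begin{remarks}
i) We do not settle SS4, and we do not know whether $V$ contains an exotic sphere. Nor is SS4 settled by the exotic 4-spheres announced in \cite{OA}, since once punctured they do not embed in $S^4$; see \cite{Ve}. We make no use of them.

ii) Exotic hypersurfaces in other 4-manifolds were found by Konno, Mukherjee and Taniguchi \cite{KMuT}. To our knowledge neither $V_1$ nor $\stwostwo$ was known to contain the spheres or balls above. Kang, Park and Taniguchi \cite{KPT} recently found an exotic diffeomorphism of $S^4$, using a $\BZ/2$ invariant of Lin and Mukherjee \cite{LM}. Implanting it in a ball does not move $S$. Our obstruction takes values in the same $\BZ/2$, but it lives on the top cell of the Picard circle of $V_1$, where diffeomorphisms supported in the $\stwostwo$ summand contribute nothing.

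iii) Our $\phi$ is the Dehn twist along a copy of the Brieskorn sphere $\Sigma(2,3,13)$. This sphere bounds a contractible manifold \cite{AK}, on which the twist is exotic rel boundary by Konno, Mallick and Taniguchi \cite{KMaT}. Such twists have also been used on closed aspherical manifolds \cite{KLMM}. The new point is an embedding in $V_1$ whose complement detects the twist.
\end{remarks}

The proof goes as follows. In \S\ref{discs} we do a knot surgery in a cusp neighborhood and find a disc that replaces the section destroyed by the surgery. Its exterior $N$ is bounded by $\Sigma(2,3,13)$. In \S\ref{standard} we cap $N$ with a contractible manifold and recognize the result as Scharlemann's manifold, which is $V_1$ by a theorem of Akbulut. In \S\ref{invariant} we set up the obstruction, and in \S\ref{computation} we find that it is a product $mn$ mod 2. Here $n=\pm1$ because $N$ also lies in a closed symplectic manifold, and $m=\pm1$ by a fixed point calculation.

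\vskip 8pt
\noindent\textbf{Conventions}: Manifolds are oriented. Manifolds, maps and isotopies are smooth unless they are called topological. We write $-X$ for $X$ with the opposite orientation and $\nu A$ for an open tubular neighborhood of $A$. Throughout, $Y=\Sigma(2,3,13)$, oriented as the boundary of its negative definite plumbing. It is $-1/2$ surgery on the right handed trefoil.

\section{Spheres and diffeomorphisms of $V_1$}

\begin{notation}
Let $\gamma=S^1\times y_0\subset V_1$ and $x=\gamma\cap S$. The closed complement $H$ of a regular neighborhood of $S\cup\gamma$ is a punctured $\stwostwo$. Let $\mG$ be the group of diffeomorphisms of $V_1$ that are the identity near $\gamma$ and act trivially on $\pi_2(V_1,x)$.
\end{notation}

\begin{lemma}\label{support}
If $f\in\mG$ and $f(S)$ is isotopic to $S$, then $f$ is isotopic, fixing $x$, to a diffeomorphism supported in $H$.
\end{lemma}

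\begin{proof}
After isotopy $f(S)=S$. Both the orientation and the coorientation of $S$ are preserved, so by Cerf \cite{Ce} we may make $f$ the identity near $S$. The complement of $S$ is simply connected, and homotopic arcs in a 4-manifold are isotopic, so we may also make $f$ the identity on $\gamma$. The original $f$ preserved each spin structure, hence the new one preserves the normal framing of $\gamma$ up to homotopy. Thus $f$ is isotopic to some $\psi$ supported in $H$.

Suppose that $x$ travels $k$ times around $S^1$ during this isotopy. The module $\pi_2(V_1,x)$ is free over $\BZ[t^{\pm1}]$ on $\Rs$ and $\Gs$, and $\psi$ acts on it by an integer matrix. It also acts by $t^{\pm k}$, since $f$ acts trivially. Hence $k=0$, and the isotopy can be deformed to fix $x$.
\end{proof}

\begin{lemma}\label{topological}
A compact contractible 4-manifold $W\subset V_1$ can be isotoped off $\gamma$. After this is done, any diffeomorphism supported in $W$ lies in $\mG$ and is topologically isotopic to $\id$ by an isotopy supported in $W$.
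\end{lemma}

\begin{proof}
By van Kampen's theorem a generator of $\pi_1(V_1)$ is represented by an embedded loop missing $W$, and this loop is isotopic to $\gamma$. Every homeomorphism of a compact contractible 4-manifold that fixes the boundary is isotopic to $\id$ rel boundary \cite[Theorem A]{OP}. The rest follows.
\end{proof}

\section{Two discs}\label{discs}

\begin{notation}
Let $B$ be the closed unit disc in $\BC$ and $\pi:C\to B$ the family of projective cubics $y^2=x^3+x+z$, $z\in B$. This is a Lefschetz fibration with two critical values $z_1,z_2$. Its total space is the \emph{cusp neighborhood}, obtained by attaching a 0-framed 2-handle to $B^4$ along the right handed trefoil. The section at infinity is bounded by a meridian of the trefoil and induces the 0-framing on it. See \cite[\S8.2--8.3]{GS}. The vertical vector field $\xi$ dual to $dx/y$ is translation invariant on each regular fiber and vanishes only at the two critical points.

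Choose a small disc $B_0\subset\inte B$ of regular values. For $i=1,2$ choose disjoint arcs that run from $\partial B_0$ through $z_i$ to $\partial B$. Over the inner and outer halves of the $i$th arc lie thimbles $\Theta_i^-$ and $\Theta_i^+$, which meet transversely at the critical point. Let $B_i$ be a half disc neighborhood in $B$ of the outer half of the arc. Over the complement of $B_1\cup B_2$ we trivialize $C$ as a bundle of groups with fiber $F=T^2$. The vanishing cycles meet once, so there is a basis $t,\mu$ of $H_1(F)$ in which they are $\mu$ and $\mu+t$.
\end{notation}

\begin{notation}\label{borromean}
In $T^3=\BR^3/\BZ^3$ consider the disjoint circles
$$c_1=\{(s,0,\tfrac12)\},\qquad c_2=\{(\tfrac12,s,0)\},\qquad c_3=\{(0,\tfrac12,s)\}.$$
Their exterior is the exterior of the Borromean rings $L_1\cup L_2\cup L_3$. A translate of $c_i$ is a meridian of $L_i$, and a meridian of $c_i$ is a longitude of $L_i$.
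\end{notation}

\begin{construction}
Let $\hat M$ be surgery on the Borromean rings with coefficients $(0,1,0)$. It arises from $T^3$ by surgery on $c_2$ alone. Let $M=\hat M\setminus\nu c_1$. Blowing down $L_2$ turns $L_1\cup L_3$ into a Whitehead link. So $M$ is the exterior of a knot $K\subset S^1\times S^2$ which bounds an immersed disc with a single clasp. Define
$$C_M=(C\setminus\pi^{-1}(\inte B_0))\cup (S^1\times M),$$
where the $S^1$ factor, the meridian of $K$ and the longitude $\lambda$ of $K$ are glued respectively to $t$, $\mu$ and $\partial B_0$. This is knot surgery in the sense of \cite{FS1}.
\end{construction}

\begin{definition}
A \emph{section disc} in $C$ or $C_M$ is a properly embedded disc $D$ whose boundary is a section of $\partial C\to\partial B$. Let $e(D)$ be its normal Euler number relative to the framing of $\partial D$ given by $\xi$.
\end{definition}

\begin{lemma}\label{boundary}
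If $e(D)=-2$, then the exterior of $D$ has boundary $Y$.
\end{lemma}

\begin{proof}
The monodromy $A$ of $\partial C$ has $\det(A-1)=1$, so any two sections of $\partial C$ are isotopic through sections. Therefore $\partial D$, framed by $\xi$, is a 0-framed meridian of the trefoil. The boundary of the exterior is obtained by surgery on $\partial D$ with the framing induced by $D$, which is $-e(D)=2$. A slam dunk gives $-1/2$ surgery on the trefoil.
\end{proof}

The next construction is modeled on the pseudo-sections of Fintushel and Stern \cite{FS2}. They use two parallel vanishing cycles and obtain an immersed disc. We use the two vanishing cycles of a cusp and obtain an embedded one.

\begin{lemma}\label{clasp}
There is a section disc $D\subset C_M$ with $e(D)=-2$ that meets $\Theta_1^+$ transversely in one point.
\end{lemma}

\begin{proof}
The clasp disc meets $M$ in an immersed pair of pants $\iota:\Pi\to M$. Its boundary consists of two meridians $m_1,m_2$ of $K$ and a curve $\ell$ that crosses each meridian once. The double points of $\iota$ form one arc, whose preimage is a pair of disjoint arcs $\delta_1,\delta_2\subset\Pi$.

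The degrees of a map $h:\Pi\to S^1$ on $m_1$ and $m_2$ can be prescribed freely. Choose them so that $(h,\iota):\Pi\to S^1\times M$ sends these curves to the classes $\pm\mu$ and $\pm(\mu+t)$. Homotope $h$ so that it is constant on $\delta_1$ and takes a different constant value on $\delta_2$. Then $(h,\iota)$ is an embedding. We may assume that it sends $m_i$ to $\partial\Theta_i^-$. It sends $\ell$ to a section over $\partial B_0$.

Extend this section to a section $\sigma$ of $\pi$ over $B\setminus\inte B_0$ that misses all four thimbles. This can be done over the two arcs, because there each fiber minus the thimbles is an open annulus of regular points. The rest of the base deformation retracts to the union of $\partial B_0$ and the arcs, so there is no further obstruction. Set
$$D=\Theta_1^-\cup\Theta_2^-\cup(h,\iota)(\Pi)\cup\sigma .$$
This is an embedded disc, and it meets $\Theta_1^+$ only at the critical point.

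The field $\partial/\partial t$ is nowhere tangent to the pair of pants, and $\xi$ is nowhere tangent to $\sigma$. Over $B_0$ the two are homotopic through nonzero vertical fields. On $\partial\Theta_i^-$ the field $\partial/\partial t$ gives the fiber framing, relative to which a thimble has Euler number $-1$. Hence $e(D)=-2$.
\end{proof}

\begin{lemma}\label{node}
There is a section disc $D'\subset C$ with $e(D')=-2$ and contractible exterior that agrees with $\sigma$ over $B_1$ and over $B_2\cap\partial B$.
\end{lemma}

\begin{proof}
Choose holomorphic coordinates $(p,q)$ at the second critical point with $\pi=z_2+pq$. The embedded disc $w\mapsto(w^2,\bar w)$ projects to the base by $w\mapsto z_2+|w|^2w$. So it is the graph of a continuous local section which is smooth except at $z_2$. Extend this section over $B$, smoothly away from $z_2$, so that it agrees with $\sigma$ where required. Again the extension problem is 1-dimensional. Let $D'$ be the graph.

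The field $\xi$ is nonzero and transverse to $D'$ except at $w=0$. Near there it is a nonvanishing multiple of $(p,-q)=(w^2,-\bar w)$. Adding the tangent vector $(2w^2,\bar w)$ gives $(3w^2,0)$. Since $D'$ is oriented by $\bar q$ at the origin, its normal plane is oriented by $\bar p$. So the zero has index $-2$, and $e(D')=-2$.

The group $\pi_1(C\setminus D')$ is generated by the group of a punctured regular fiber together with meridians of the two singular fibers, and these meridians bound discs. The curve $\partial\Theta_1^+$ is null-homotopic in $C\setminus D'$ and belongs to a free basis of the group of the punctured fiber. So $\pi_1(C\setminus D')$ is cyclic. Its abelianization is generated by the meridian of $D'$, which bounds a punctured fiber. Thus the exterior is simply connected. It has connected boundary and Euler characteristic 1, so it is contractible.
\end{proof}

\begin{definition}\label{Z}
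Let $N=C_M\setminus\nu D$ and $W=-(C\setminus\nu D')$. Let $g:\partial C\to\partial C$ be the fiberwise translation taking $\partial D$ to $\partial D'$. It preserves $\xi$, and $e(D)=e(D')$, so it induces an identification of $\partial N=Y$ with $-\partial W$. Set
$$Z=N\cup_Y W .$$
\end{definition}

\section{Recognizing $V_1$}\label{standard}

In this section we prove the following.

\begin{proposition}\label{is standard}
$Z$ is diffeomorphic to $V_1$.
\end{proposition}

We use two known results.

\begin{lemma}[Gompf {\cite[Lemma 2.2]{Go2}}]\label{fishtail}
Let $T$ be a torus with trivial normal bundle in a 4-manifold $X$. Suppose that an essential circle in $T$ bounds an embedded disc $E$ with interior disjoint from $T$, whose Euler number relative to the framing given by $T$ is $\pm1$. Let $a=E\cap\partial\nu T$ and let $\mu_T$ be the meridian of $T$. Then for every $k$, the torus surgery on $T$ with new meridian $\mu_T+ka$ yields a manifold diffeomorphic to $X$.
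\end{lemma}

\begin{theorem}[Akbulut \cite{Ak}; see also Tange \cite{Tan}]\label{akbulut}
Let $\Sigma$ be the Poincar\'e sphere, presented by $-1$ surgery on the left handed trefoil. The spin manifold obtained from $S^1\times\Sigma$ by surgery on a meridian of the trefoil is diffeomorphic to $V_1$.
\end{theorem}

\begin{definition}
For $A\in SL_3(\BZ)$ let $X_A$ be the mapping torus of $A:T^3\to T^3$. For primitive $v\in\BZ^3$ let $Z(A,v)$ be the result of surgery on a straight circle in direction $v$ in a fiber. Of the two framings we use the one that is not translation invariant.
\end{definition}

A spin structure on $X_A$ that is translation invariant on the fibers extends over this surgery. So $Z(A,v)$ is spin.

\begin{lemma}\label{bundle}
$\pi_1(Z)=\BZ$, and $Z$ is diffeomorphic to some $Z(A,v)$.
\end{lemma}

\begin{proof}
Let $U=C_M\cup_g-C$. It contains the sphere $R=D\cup D'$, which has trivial normal bundle, and $Z$ is the result of surgery on $R$. The map $g$ is the identity over the arcs $B_i\cap\partial B$. So $U$ also contains the double $G$ of $\Theta_1^+$, a sphere with trivial normal bundle. By Lemmas \ref{clasp} and \ref{node}, $G$ meets $R$ transversely in one point. Hence $U=Z\#\stwostwo$, and $Z$ is also the result of surgery on $G$.

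The manifold $C_M$ is $S^1\times M$ with 2-handles attached along $\mu$ and $\mu+t$, so $\pi_1(C_M)=\pi_1(S^1\times S^2)=\BZ$. To get $U$ one adds a 4-handle and a 2-handle along a section of $\partial C$, and this section bounds $D$. Thus $\pi_1(Z)=\pi_1(U)=\BZ$.

Now $\pi^{-1}(B_i)$ is $F\times B_i$ with a 2-handle attached along the vanishing cycle in a fiber over $\partial B$. The framing is $-1$ relative to the fiber and the cocore is $\Theta_i^+$. Its double in $U$ is therefore obtained from $F\times D^2$ by surgery on the vanishing cycle, with the framing that is not translation invariant. For $i=1$ the belt sphere of this surgery is $G$. Let $X$ be the result of undoing both surgeries in $U$. Then $Z$ is obtained from $X$ by the second surgery alone.

Because $g$ acts by translations, $X$ is the union of $S^1\times M$ and a principal $F$-bundle over a disc. So $X$ is obtained from $S^1\times\hat M$ by a torus surgery on $S^1\times c_1$ with new meridian $\lambda+j\mu+kt$, for some $j,k$. In turn $S^1\times\hat M$ is obtained from $S^1\times T^3$ by a torus surgery on $S^1\times c_2$. In each case the new meridian is the old one plus a class in the torus, pushed off by a translation. The two tori are linear and lie in different levels of the last coordinate of $T^3$. Such a surgery amounts to cutting along the level and regluing by a Dehn twist. Hence $X=X_A$ for some $A$. The second surgery circle can be moved through $F$-orbits into $S^1\times\partial M$, where it is a straight circle in a third level.
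\end{proof}

\noindent\emph{Proof of Proposition \ref{is standard}}: Write $Z=Z(A,v)$. Suppose that a torus $T\subset X_A$ misses the surgery circle, is invariant near one of its circles under translation by $\BR v$, and is joined to the surgery circle by an invariant annulus starting at that circle. The annulus and a surgery disc then form a disc $E$ as in Lemma \ref{fishtail}. It has Euler number $\pm1$ by our choice of framing. So we may do the corresponding surgery on $T\subset X_A$ without changing $Z$. We do this twice.

\vskip 6pt
\noindent\emph{Step 1}: We may assume that $A$ permutes the standard basis cyclically and that $v=e_1$.

\vskip 4pt
Since $\pi_1(Z)=\BZ$, the vectors $A^iv$ generate $\BZ^3$. By the Cayley--Hamilton theorem $e_1=v$, $e_2=Av$, $e_3=A^2v$ is a basis, and $Ae_3=e_1+pe_2+qe_3$ for some integers $p,q$. Take for $T$ a linear torus in a fiber, parallel to $v$. The surgery replaces $A$ by $\Delta A$, and by varying $T$ and $k$ we get any $\Delta$ of the form
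$$\Delta e_1=e_1,\qquad \Delta e_2=e_2+re_1,\qquad \Delta e_3=e_3+se_1 .$$
The characteristic polynomial of $\Delta A$ is $u^3-(r+q)u^2+(rq-s-p)u-1$. Choose $r$ and $s$ to make it $u^3-1$. The vectors $v,\Delta Av,(\Delta A)^2v$ still form a basis, and $\Delta A$ permutes them cyclically.

\vskip 6pt
\noindent\emph{Step 2}: $Z$ is the manifold of Theorem \ref{akbulut}.

\vskip 4pt
The monodromy now permutes the circles $c_1,c_2,c_3$ of Notation \ref{borromean} cyclically, so they sweep out one torus $T\subset X_A$. Place the surgery circle parallel and close to $c_1$. Surgery on $T$ with a suitable $k=\pm1$ changes every fiber into $(-1,-1,-1)$ surgery on the Borromean rings. Blowing down $L_2$ and $L_3$ identifies this fiber with $\Sigma$, and the surgery circle with a meridian of the trefoil. Every orientation preserving diffeomorphism of $\Sigma$ is isotopic to $\id$ \cite{BO}, so the new bundle is $S^1\times\Sigma$. As $Z$ is spin, Theorem \ref{akbulut} applies.\qed

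\begin{definition}
Identify $Z$ with $V_1$ so that $W$ misses $\gamma$. We can do so preserving orientation, since $V_1$ has a reflection $r$ that preserves $S$ and fixes $\gamma$ pointwise. Let $\phi\in\mG$ be the \emph{Dehn twist along $Y$}. It is supported in a collar $Y\times[0,1]\subset\inte W$, where it turns $Y\times s$ once around the Seifert circle action as $s$ goes from 0 to 1. Let $\bar\phi=r\phi r^{-1}\in\mG$.
\end{definition}

\section{The obstruction}\label{invariant}

\begin{notation}
Let $\BT$ be the identity component of $\Pin$ and $\tR$ the sign representation. Stable maps are formed using the representations $\BR$, $\tR$ and $\BH$, and they are $\Pin$-equivariant unless marked with $\BT$. The \emph{fixed part} of a map is its restriction to the $\BT$-fixed sets. A loop of stable maps $E\to E'$ is a map $S^1_+\wedge E\to E'$. Its \emph{reduced class} is its component in $[S^1\wedge E,E']$. Let $\epsilon:\Pin_+\to S^0$ be the projection. Let $J\in[S^1,S^0]^{\BT}$ be the reduced class of the loop of rotations $z\mapsto e^{i\theta}z$ of $S^{\BC}$.
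\end{notation}

\begin{lemma}\label{groups}
i) An element of $[S^0,S^0]$ or $[S^1,S^{\tR}]$ with null fixed part is zero.

ii) $[S^0,\Pin_+]=0$ and $[S^1,\Pin_+]\cong\BZ$. If $\tau$ generates the latter, then $\alpha=\epsilon\tau$ has order two in the finite group $[S^1,S^0]$.

iii) There is a homomorphism $d:[S^1,S^0]^{\BT}\to\BZ$ with $d(J)=1$.
\end{lemma}

\begin{proof}
We use the Adams and Wirthm\"uller isomorphisms and the tom Dieck splitting \cite{LMS}. The classes in $[S^k,S^{j\tR}]$ with null fixed part come from $[S^k,E\Pin_+\wedge S^{j\tR}]$. This is the $k$th stable homotopy group of the Thom space of $(j+1)\tR$ over $B\Pin$, which vanishes for $k\le j$. That proves i).

We have $[S^k,\Pin_+]\cong\pi^s_{k-1}$. For $k=1$, $j=0$ the group of the Thom space is $\BZ/2$, generated by its bottom cell, which is the image of $\tau$. It injects into $[S^1,S^0]$ by the splitting; compare \cite{LM} and \cite[\S2]{KPT}. The quotient lies in the first $\BZ/2$-equivariant stable stem, which is finite. That proves ii).

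Finally $[S^1,S^0]^{\BT}=\pi_1^s\oplus\BZ$. On a loop of maps that are the identity near the fixed set, the second coordinate counts the free orbits of zeros. Represent $J$ by $z\mapsto(1-b(|z|)+b(|z|)e^{i\theta})z$, where $b$ increases from 0 to 1. There is one such orbit, and it is transverse.
\end{proof}

We next recall the gluing theorem for the Bauer--Furuta invariant \cite{BF}. Let $X=X_0\cup X_1$ be a closed spin$^c$ 4-manifold split along an integral homology sphere $Y_0=\partial X_0$, with $b_1(X_1)=0$ and with a base point in $X_0$. Let $\SWF(Y_0)$ be Manolescu's Floer spectrum \cite{Ma1}, \cite{Ma3}. Let $I_0$ be the Dirac index bundle over the Picard torus of $X_0$, and $I_1$ the Dirac index of $X_1$. Both are normalized to have rank $(c_1^2-\sigma)/8$, where $\sigma$ now denotes signature.

\begin{theorem}\label{gluing}
i) There are stable maps
$$\BF(X_0):\Th(I_0)\to S^{H^+(X_0)}\wedge\SWF(Y_0),$$
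$$\BF(X_1):S^{I_1}\wedge\SWF(Y_0)\to S^{H^+(X_1)}$$
whose composition is $\BF(X)$. They are $\BT$-equivariant, and $\Pin$-equivariant for spin structures. The fixed part of $\BF(X_0)$ is pulled back from a point of the Picard torus.

ii) Suppose that $X_1$ is spin and simply connected with signature zero. Let $f$ be a diffeomorphism supported in $\inte X_1$ and acting trivially on homology. Lift it to the spin structure so that the lift is the identity near $Y_0$. Then the mapping torus of $f|X_1$ has a reduced class
$$\beta(f)\in[S^1\wedge\SWF(Y_0),S^{H^+(X_1)}],$$
which is additive in $f$ and has null fixed part. The reduced class of the mapping torus of $f$ on $X$ is $\beta(f)\circ\BF(X_0)$.
\end{theorem}

In ii) the index bundle of the closed family is identified with $I_0\oplus I_1$ by linear gluing. The first summand is constant along the base circle. The second is a quaternionic bundle over that circle, and we use its quaternionic trivialization, which is unique up to homotopy.

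Part i) is due to Manolescu \cite{Ma2}; see \cite{KLS} for a treatment that includes $b_1>0$ and $\Pin$. Part ii) is the same theorem with a parameter. The parameter ranges over a circle and changes the metric only in $\inte X_1$, so one Conley index for $Y_0$ and one set of constants serve for all its values. For these families versions see \cite{KT}, \cite{KMaT} and \cite{Li}.

\begin{definition}
Fix a spin structure on $V_1$ and let $\Pic$ be the Picard circle. The group $\Pin$ acts on it through a reflection, so $\Pic\cong S^{\tR}$ and $\Pic_+\simeq S^0\vee S^{\tR}$ stably. Thus for any spectrum $E$,
\begin{equation}\label{split}
[S^k\wedge\Pic_+,S^{\tR}\wedge E]=[S^k,S^{\tR}\wedge E]\oplus[S^k,E].
\end{equation}
The first summand consists of the classes pulled back from a point. Call the second coordinate the \emph{top component}.

The index bundle of $V_1$ over $\Pic$ has rank zero and is equivariantly trivial. Fix a trivialization. For $f\in\mG$, a spin lift of $f$ gives a spin mapping torus with the section $x$. Suppose that the trivialization extends over $S^1\times\Pic$. Since $b^+(V_1)=1$, the families Bauer--Furuta invariant then has a reduced class
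$$\Xi(f)\in[S^1\wedge\Pic_+,S^{\tR}].$$
\end{definition}

\begin{lemma}\label{vanishing}
The class $\Xi(f)$ is additive and is invariant under isotopy fixing $x$. Its vanishing does not depend on the choices. If $f\in\mG$ and $f(S)$ is isotopic to $S$, then $\Xi(f)$ is defined and is zero.
\end{lemma}

\begin{proof}
An equivariant automorphism of $\Pic\times\BH^n$ is a path in $U(2n)$ with both ends in $Sp(n)$. Since $\pi_2U(2n)=\pi_1Sp(n)=0$, every component of the space of such paths is simply connected. So the extension of the trivialization is unique up to homotopy. Changing the trivialization over $\Pic$ composes $\Xi(f)$ with an equivalence.

There is a circle action on $V_1$ with a fixed surface through $x$, obtained by rotating $S^3$ about a great circle and one $S^2$ factor about its poles. It lifts to a path joining the two spin lifts of $\id$, so the lift of $f$ does not matter. An isotopy fixing $x$ gives an isomorphism of mapping tori with section. Additivity follows by concatenating loops.

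For the last statement, Lemma \ref{support} lets us assume that $f$ is supported in $H$. Apply Theorem \ref{gluing} with $X_1=H$ and $Y_0=S^3$. Then $\beta(f)\in[S^1,S^{\tR}]$ has null fixed part, so it is zero by Lemma \ref{groups} i).
\end{proof}

\section{Computing the obstruction}\label{computation}

By Manolescu's calculation \cite[\S3.8]{Ma3} and duality,
\begin{equation}\label{swf}
\SWF(Y)\simeq S^0\vee\Sigma^{-1}\Pin_+,\qquad \SWF(-Y)\simeq S^0\vee\Pin_+ .
\end{equation}

\begin{definition}\label{mn}
The top component of $\BF(N)$ lies in $[S^0,\SWF(Y)]$ and has null fixed part. By Lemma \ref{groups} it equals $(0,n\tau)$ for an integer $n$. The restriction of $\beta(\phi):S^1\wedge\SWF(Y)\to S^0$ to the summand $\Pin_+$ equals $m\epsilon$ for an integer $m$. Let $\beta_0\in[S^1,S^0]$ be its restriction to the other summand.
\end{definition}

\begin{proposition}\label{n}
$n=\pm1$.
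\end{proposition}

\begin{proof}
Embed $C$ in an elliptic $K3$ surface as a union of fibers, and let $X$ be the result of replacing $C$ by $C_M$. The circle $c_2$ lies in a level of the first coordinate of $T^3$. So $\hat M$ is a torus bundle over the circle, whose monodromy is a Dehn twist, and $c_1$ is a section. Thus $S^1\times\hat M$ has symplectic forms with trivial canonical class for which $S^1\times c_1$ is symplectic, and they realize all orientations of this torus and its normal bundle. The manifold $X$ is the fiber sum of $K3$ and $S^1\times\hat M$, hence is symplectic \cite{Go1}. It has $\pi_1=\BZ$, $\chi=24$ and signature $-16$, so $b^+=4$. By Taubes \cite{Tau} the Seiberg--Witten invariant of its canonical spin$^c$ structure $\fs$ is $\pm1$.

The class $c_1(\fs)$ vanishes on both pieces of the fiber sum, so it is dual to a combination of the tori $F$, $t\times\lambda$ and $\mu\times\lambda$. The last two bound in $S^1\times M$, and $F$ can be moved off $C_M$. Since $H^2(N)\cong H^2(V_1)$ is torsion free, $\fs|N$ comes from the spin structure.

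Write $X=N\cup_YQ$. Then $b_1(Q)=0$ and $\BF(X)=\BF(Q)\circ\BF(N)$. As $b^+>b_1+1$, the Seiberg--Witten invariant is the image of $\BF(X)$ under the homomorphism that counts orbits of zeros \cite{BF}. Decompose $\BF(N)$ according to \eqref{split}. The part pulled back from a point contributes nothing, because its orbits of zeros form the product of $\Pic$ with a manifold of dimension $-1$. The top component contributes a multiple of $n$. So $n$ divides 1.
\end{proof}

\begin{proposition}\label{m}
$m=\pm1$.
\end{proposition}

\begin{proof}
Let $P$ be the negative definite plumbing bounded by $Y$. It has a central sphere $E_0$ of square $-1$ and three legs: $E_1$ of square $-2$, $E_2$ of square $-3$, and the chain $E_3,E_4$ of squares $-7,-2$. The Seifert action extends over $P$, fixing $E_0$ and preserving each $E_i$. Let $L$ be the equivariant line bundle of the invariant divisor
$$8E_0+4E_1+3E_2+2E_3+E_4 .$$
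It is equivariantly trivial near $Y$. Its degrees on $E_0,\dots,E_4$ are $1,0,-1,-5,0$. So it is the determinant of a spin$^c$ structure $\fs$, with $c_1(\fs)^2=-5=\sigma(P)$. We obtain a $\BT$-equivariant map $\BF(P):S^0\to\SWF(Y)$.

Let $\rho_\theta$ be the circle action run at twice its speed. It lifts to $\fs$, and near $Y$ the lift preserves the spin structure. Choose an invariant metric and connection that are of product form near $Y$, where the connection is the spin connection. The Atiyah--Patodi--Singer index $\Ind(P,\fs)$ is then a virtual representation of $\rho$. Let $k$ be the weight of its determinant.

\vskip 6pt
\noindent\emph{Step 1}: $2\beta(\phi)\circ\BF(P)=\pm kJ$ in $[S^1,S^0]^{\BT}$.

\vskip 4pt
Consider the bundle over the circle whose fiber over $\theta$ is $P\cup W$, glued by $\rho_\theta$. If we use the product structure on the $P$ side, it is the mapping torus of $\phi^{\pm2}$. If we use the product structure on the $W$ side and transport it to $P$ by $\rho$, it is a constant family. The second description trivializes the index bundle of the $W$ side quaternionically. So the trivialization of the total index bundle used in Theorem \ref{gluing} ii) differs from the constant one by the action of $\rho_\theta$ on $\Ind(P,\fs)$. This loop represents $\pm k\in\pi_1U$.

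In the constant trivialization the families invariant is the constant loop at $\BF(P\cup W)$. This map is the identity, since $[S^0,S^0]^{\BT}=\BZ$ is detected by the fixed part. In the trivialization of Theorem \ref{gluing} the reduced class is therefore $\pm kJ$. By that theorem it is also $\pm2\beta(\phi)\circ\BF(P)$.

\vskip 6pt
\noindent\emph{Step 2}: $k=\pm2$.

\vskip 4pt
The representation $\Ind(P,\bar\fs)$ is the conjugate of $\Ind(P,\fs)$. In the equivariant index theorem \cite{Do} the boundary terms for $\fs$ and $\bar\fs$ agree. Hence the difference of the two characters is $\int_P(e^{c/2}-e^{-c/2})\hat A$, evaluated by localization, where $c$ is the equivariant first Chern class of $L$. Comparing linear terms gives
$$k=\pm2\cdot\frac1{48}\int_P(c^3-c\,p_1).$$
Here the integral is computed for the action at its original speed with equivariant parameter 1, and the factor 2 accounts for the doubling.

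An isolated fixed point with weights $(a,b)$ contributes $c(c^2-a^2-b^2)/ab$. There are four of them.
$$\begin{array}{c|cccc}
\text{location}&E_1&E_2&E_3\cap E_4&E_4\\ \hline
(a,b)&(-1,2)&(-1,3)&(-1,7)&(-7,13)\\
c&8&9&13&13\\
\text{contribution}&-236&-213&-221&7
\end{array}$$
Let $h$ be the positive generator of $H^2(E_0)$. On $E_0$ we have $c=8+h$, the normal Euler class is $1-h$, and $p_1=1-2h$. So $E_0$ contributes
$$\int_{E_0}\frac{(512+192h)-(8-15h)}{1-h}=711 .$$
The total is $711-663=48$, which proves Step 2.

\vskip 6pt
To finish, write $\BF(P)=(f_0,f_1)$ according to \eqref{swf}. Then
$$\beta(\phi)\circ\BF(P)=\beta_0f_0+m\,\epsilon f_1 .$$
The first term has finite order by Lemma \ref{groups} ii). Applying $d$ and Steps 1 and 2, we get $2m\,d(\epsilon f_1)=\pm2$.
\end{proof}

\begin{proposition}\label{nonzero}
$\Xi(\phi)\neq0$ and $\Xi(\bar\phi)=0$.
\end{proposition}

\begin{proof}
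By Theorem \ref{gluing}, $\Xi(\phi)$ is defined and equals $\beta(\phi)\circ\BF(N)$. Its top component is $mn\,\epsilon\tau=\alpha\ne0$.

The class $\Xi(\bar\phi)$ is that of $\phi$ on $-V_1=(-N)\cup(-W)$. The top component of $\BF(-N)$ lies in $[S^0,S^0\vee\Pin_+]$ and has null fixed part, so it is zero by Lemma \ref{groups}. Thus $\Xi(\bar\phi)$ is pulled back from an element of $[S^1,S^{\tR}]$ with null fixed part, which is zero as well.
\end{proof}

\section{Exotic spheres, exotic balls and stable isotopy}

\noindent\emph{Proof of Theorem \ref{main}}: By Lemma \ref{topological} the spheres
$$S,\qquad \bar\phi(S),\qquad \phi(S),\qquad \phi\bar\phi(S)$$
are topologically isotopic. Suppose that $f\in\{\id,\bar\phi\}$ and $f'\in\{\phi,\phi\bar\phi\}$. Then $\Xi(f^{-1}f')=\Xi(\phi)\neq0$, so $f(S)$ is not isotopic to $f'(S)$ by Lemma \ref{vanishing}. In particular $\phi(S)$ is exotic. Applying the reflection $r$ shows that $\bar\phi(S)$ is not isotopic to $S$. Applying $\phi$ then shows that $\phi\bar\phi(S)$ is not isotopic to $\phi(S)$.\qed

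\vskip 8pt
\noindent\emph{Proof of Theorem \ref{balls}}: The manifold $V_1\setminus\nu\gamma$ is the exterior of the unknot in $\stwostwo$, and $S$ meets it in the standard spanning ball. The maps $\phi$ and $\bar\phi$ are supported in this exterior, and so are their topological isotopies to $\id$. So the four spheres give four spanning balls that are topologically isotopic rel boundary.

Given a smooth isotopy rel boundary between two of them, remove a thin neighborhood of the unknot. The balls then meet the boundary $S^1\times S^2$ in graphs of maps $S^2\to S^1$. These maps extend over $B^3$, continuously in time and by constants at the two ends. Capping off with the graphs of the extensions gives an isotopy between two of the spheres, contradicting Theorem \ref{main}.\qed

\vskip 8pt
\noindent\emph{Proof of Corollary \ref{alternative}}: Suppose that i) fails. After isotopy $\phi(\Rs)$ and $\Rs$ are homotopic spheres with the common dual $\Gs$. The group $\pi_1(V_1)$ has no 2-torsion, so by the light bulb theorem \cite{Ga1} we may isotope $\phi$ to fix $\Rs$. A second application, with $\Rs$ as the common dual, makes $\phi$ the identity near $\Rs\cup\Gs$; compare \cite[\S2]{Ga2}. Thus $\phi$ is isotopic to the stabilization of a diffeomorphism $\psi$ of $V$. This $\psi$ acts trivially on homology and on spin structures, so it is homotopic to $\id$. Rotations of $V$ realize every loop of frames, so the stabilization of $\psi$ is well defined up to isotopy. It is not isotopic to $\id$, by Theorem \ref{main}.\qed

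\begin{remark}
The construction does not descend to $V$ in any evident way. No homologically essential 2-sphere with trivial normal bundle can be disjoint from $W$, since it would lie in the symplectic manifold of Proposition \ref{n} and force its Seiberg--Witten invariants to vanish.
\end{remark}

\begin{question}
Which alternative of Corollary \ref{alternative} holds? Does $S^1\times S^3$ contain an exotic sphere? A negative answer to the second question would prove SS4.
\end{question}

\begin{thebibliography}{KLMM}

\bibitem[Ak]{Ak} S. Akbulut, \emph{Scharlemann's manifold is standard}, Ann. of Math. 149 (1999), 497--510.

\bibitem[AK]{AK} S. Akbulut and R. Kirby, \emph{Mazur manifolds}, Michigan Math. J. 26 (1979), 259--284.

\bibitem[BF]{BF} S. Bauer and M. Furuta, \emph{A stable cohomotopy refinement of Seiberg--Witten invariants I}, Invent. Math. 155 (2004), 1--19.

\bibitem[BO]{BO} M. Boileau and J.-P. Otal, \emph{Scindements de Heegaard et groupe des hom\'eotopies des petites vari\'et\'es de Seifert}, Invent. Math. 106 (1991), 85--107.

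\bibitem[BG1]{BG1} R. Budney and D. Gabai, \emph{Knotted 3-balls in $S^4$}, arXiv:1912.09029.

\bibitem[BG2]{BG2} R. Budney and D. Gabai, \emph{On the automorphism groups of hyperbolic manifolds}, arXiv:2303.05010.

\bibitem[Ce]{Ce} J. Cerf, \emph{Sur les diff\'eomorphismes de la sph\`ere de dimension trois $(\Gamma_4=0)$}, Lecture Notes in Math. 53, Springer, 1968.

\bibitem[Do]{Do} H. Donnelly, \emph{Eta invariants for $G$-spaces}, Indiana Univ. Math. J. 27 (1978), 889--918.

\bibitem[FS1]{FS1} R. Fintushel and R. Stern, \emph{Knots, links, and 4-manifolds}, Invent. Math. 134 (1998), 363--400.

\bibitem[FS2]{FS2} R. Fintushel and R. Stern, \emph{Double node neighborhoods and families of simply connected 4-manifolds with $b^+=1$}, J. Amer. Math. Soc. 19 (2006), 171--180.

\bibitem[Ga1]{Ga1} D. Gabai, \emph{The 4-dimensional light bulb theorem}, J. Amer. Math. Soc. 33 (2020), 609--652.

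\bibitem[Ga2]{Ga2} D. Gabai, \emph{3-spheres in the 4-sphere and pseudo-isotopies of $S^1\times S^3$}, arXiv:2212.02004.

\bibitem[Go1]{Go1} R. Gompf, \emph{A new construction of symplectic manifolds}, Ann. of Math. 142 (1995), 527--595.

\bibitem[Go2]{Go2} R. Gompf, \emph{More Cappell--Shaneson spheres are standard}, Algebr. Geom. Topol. 10 (2010), 1665--1681.

\bibitem[GS]{GS} R. Gompf and A. Stipsicz, \emph{4-manifolds and Kirby calculus}, Grad. Stud. Math. 20, Amer. Math. Soc., 1999.

\bibitem[KPT]{KPT} S. Kang, J. Park and M. Taniguchi, \emph{Exotic diffeomorphisms and psc metrics on the 4-sphere}, arXiv:2611.37808.

\bibitem[KLS]{KLS} T. Khandhawit, J. Lin and H. Sasahira, \emph{Unfolded Seiberg--Witten Floer spectra, II: Relative invariants and the gluing theorem}, J. Differential Geom. 124 (2023), 231--316.

\bibitem[KLMM]{KLMM} H. Konno, J. Lin, A. Mukherjee and J. Mu\~noz-Ech\'aniz, \emph{Exotic diffeomorphisms on closed aspherical 4-manifolds}, arXiv:2610.21083.

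\bibitem[KMaT]{KMaT} H. Konno, A. Mallick and M. Taniguchi, \emph{Exotic Dehn twists on 4-manifolds}, arXiv:2306.08607.

\bibitem[KMuT]{KMuT} H. Konno, A. Mukherjee and M. Taniguchi, \emph{Exotic codimension-1 submanifolds in 4-manifolds and stabilizations}, arXiv:2210.05029.

\bibitem[KT]{KT} H. Konno and M. Taniguchi, \emph{The groups of diffeomorphisms and homeomorphisms of 4-manifolds with boundary}, Adv. Math. 409 (2022), 108627.

\bibitem[LMS]{LMS} L. G. Lewis, J. P. May and M. Steinberger, \emph{Equivariant stable homotopy theory}, Lecture Notes in Math. 1213, Springer, 1986.

\bibitem[Li]{Li} J. Lin, \emph{Isotopy of the Dehn twist on $K3\#K3$ after a single stabilization}, Geom. Topol. 27 (2023), 1987--2012.

\bibitem[LM]{LM} J. Lin and A. Mukherjee, \emph{Family Bauer--Furuta invariant, exotic surfaces, and Smale conjecture}, arXiv:2110.09686.

\bibitem[Ma1]{Ma1} C. Manolescu, \emph{Seiberg--Witten--Floer stable homotopy type of three-manifolds with $b_1=0$}, Geom. Topol. 7 (2003), 889--932.

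\bibitem[Ma2]{Ma2} C. Manolescu, \emph{A gluing theorem for the relative Bauer--Furuta invariants}, J. Differential Geom. 76 (2007), 117--153.

\bibitem[Ma3]{Ma3} C. Manolescu, \emph{Pin(2)-equivariant Seiberg--Witten Floer homology and the triangulation conjecture}, J. Amer. Math. Soc. 29 (2016), 147--176.

\bibitem[OA]{OA} OpenAI, \emph{Exotic four-spheres detected by Khovanov homology}, preprint, December 2026.

\bibitem[OP]{OP} P. Orson and M. Powell, \emph{Mapping class groups of simply connected 4-manifolds with boundary}, J. Differential Geom. 131 (2025).

\bibitem[Tan]{Tan} M. Tange, \emph{The link surgery of $S^2\times S^2$ and Scharlemann's manifolds}, Hiroshima Math. J. 44 (2014), 35--62.

\bibitem[Tau]{Tau} C. H. Taubes, \emph{The Seiberg--Witten invariants and symplectic forms}, Math. Res. Lett. 1 (1994), 809--822.

\bibitem[Ve]{Ve} A. Verjovsky, \emph{Conditional consequences of the proposed exotic four-spheres for four-manifolds and solenoids}, arXiv:2612.09805.

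\bibitem[Wa]{Wa} T. Watanabe, \emph{Theta-graph and diffeomorphisms of some 4-manifolds}, arXiv:2005.09545.

\end{thebibliography}

\end{document}
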